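\documentclass[12pt]{amsart}
\usepackage{amssymb}
\title[Theories depending only on the Jacobian]{Which conformal field theories depend only on the Jacobian?}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\fso}{\mathfrak{so}}
\newcommand{\fsl}{\mathfrak{sl}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\vac}{\mathbf{1}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rk}{rk}
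\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Res}{Res}

\begin{document}

\begin{abstract}
Fiore and Kriz showed that lattice conformal field theories factor through Jacobians. We prove the converse, and show that one genus detects it. A unitary or strongly rational vertex operator algebra of central charge $c$ is a lattice algebra if and only if its partition function in a single genus $g\geq\max(21,\,c+\sqrt{2c}+2)$ is a Siegel modular form. No genus independent of $c$ suffices. A variant of the theorem replaces modularity by polynomial growth.
\end{abstract}

\maketitle

\section{Introduction}

The purpose of this paper is to determine the chiral conformal field theories which see a Riemann surface only through its Jacobian. Fiore and Kriz \cite{FK} gave this property a precise meaning. They constructed a moduli space $\cJ$ of open abelian varieties, which receives a Torelli map from the worldsheets of Segal \cite{Se}, and they showed that the theory of an even lattice factors through $\cJ$. This accounts for the ``Siegel modularity'' of lattice theories. Does anything else factor through $\cJ$?

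Monodromy cannot answer the question. For a holomorphic vertex operator algebra, such as the moonshine module, the mapping class group acts on conformal blocks by scalars. Moreover, by Torelli's theorem, any function of a curve is set-theoretically a function of its Jacobian. The issue is whether the partition function extends, holomorphically and with the right symmetry, to all abelian varieties.

We show that this happens only for lattices. Let $V$ be a vertex operator algebra of central charge $c$ which is either unitary or strongly rational. Let $F_{V,g}$ be its genus $g$ partition function, divided by that of $c$ free bosons. Our main result, Theorem \ref{tmain}, is the following.

\begin{quote}
{\em Fix one genus $g\geq\max(21,\,c+\sqrt{2c}+2)$. Then $F_{V,g}$ is the restriction of a Siegel modular form of weight $c/2$ for some $\Gamma_0(N)$ if and only if $V$ is the vertex operator algebra of an even lattice.}
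\end{quote}

Three further results complete the picture. First, modularity is not essential. If $F_{V,g}$ is merely a symmetric holomorphic function of the period matrix with polynomial growth, and $g$ is large, then $V$ is a lattice algebra tensored with free bosons (Theorem \ref{tgrowth}). It follows that the lattice theories are the only strongly rational theories which factor through $\cJ$ (Corollary \ref{cfk}). Second, part of the obstruction is local and appears in genus $21$ for every $c$: the currents of $V$ must be simply laced of level one, or be those of an odd number of free fermions (Theorem \ref{tlocal}). Third, the genus in the main theorem has to grow with $c$. There is a holomorphic theory with $c=4^g$ and no currents at all whose genus $g$ partition function is a Siegel modular form (Theorem \ref{tlow}). The least genus which suffices for all theories of central charge at most $c$ is therefore at least of order $\log c$ and at most $(1+o(1))c$. We do not determine its exact order, and we do not treat non-chiral theories.

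The closest earlier work is that of Carpi and Codogni \cite{CC}. They prove that for holomorphic $V$ the series $F_{V,g}$ is a Teichm\"uller modular form, and they use linear independence of partition functions to compare such forms with Siegel modular forms. Using \cite{CSB}, they also show that a holomorphic lattice algebra is determined among unitary algebras by its partition functions in all genera. Together with Freitag's theorem on stable modular forms \cite{F1}, this yields the converse of the theorem of Fiore and Kriz for algebras which are both unitary and holomorphic, when Siegel modularity is assumed in every genus. Our argument is independent of that one. It uses a single explicit genus, and it applies to non-holomorphic, to non-unitary and to irrational theories.

Here is the method. We use only the part of the partition function which is of degree at most one in each sewing parameter. This part records invariants of the Lie algebra $V_1$, an idea which we take from Gaberdiel and Volpato \cite{GV}. If the partition function is a Fourier series in the period matrix, the invariants satisfy every linear relation which holds for all root lattices. The coefficients in such a comparison have no signs, so we look for a relation which is a sum of squares. One is supplied by the spectrum of the split Casimir operator, familiar from Vogel's work \cite{Vo}. Small weight bounds the rank of the root lattices which occur. This gives further relations, and they force the rank of $V_1$ to equal $c$.

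Section \ref{sdef} contains the definitions and the statement of the main theorem. Section \ref{scomp} compares $V_1$ with root lattices, and Section \ref{sloc} derives the local obstruction. The main theorem is proved in Section \ref{srank}. In Section \ref{sopen} we remove modularity and return to open abelian varieties. Section \ref{slow} constructs the examples in small genus.

\section{Siegel-modular theories}
\label{sdef}

All vertex operator algebras below are simple, self-dual and of CFT type, with real central charge $c$. The space $\fg=V_1$ is a Lie algebra under $[a,b]=a_0b$, and $a_1b=\kappa(a,b)\vac$ defines a nondegenerate invariant form $\kappa$ on it. We write $M$ for the Heisenberg algebra of rank one, and $V_L$ for the algebra of a positive definite even lattice $L$.

\begin{definition}
We call $V$ {\em admissible} if the following conditions hold.
\begin{enumerate}
\item The Lie algebra $\fg$ is reductive, and the zero modes of a Cartan subalgebra act semisimply on $V$.
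\item On each simple ideal of $\fg$, the form $\kappa$ is a positive integer multiple of the invariant form for which long roots have square $2$. This integer is the {\em level} of the ideal.
\end{enumerate}
\end{definition}

A strongly rational algebra (one which is also rational and $C_2$-cofinite) is admissible by the theorems of Dong and Mason \cite{DM1,DM2}. A unitary algebra \cite{CKLW} is admissible because $\fg$ then has a compact real form acting unitarily on $V$, and unitary vacuum modules of affine Lie algebras have integral level \cite{Kac}.

\begin{construction}
We recall the partition function in Schottky coordinates, following \cite{TW}. Take distinct points $w_{\pm1},\dots,w_{\pm g}\in\C$ and small parameters $\rho_1,\dots,\rho_g$. Sew $g$ handles to the sphere by the relations $(z'-w_{-i})(z-w_i)=\rho_i$, and let $\Omega$ be the period matrix of the resulting surface. Put
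\[
Z_{V,g}=\sum_{n_1,\dots,n_g\geq0}\rho_1^{n_1}\cdots\rho_g^{n_g}\sum_{b_1,\dots,b_g}
\Big\langle\vac',\prod_{i=1}^gY(b_i,w_i)Y(\bar b_i,w_{-i})\,\vac\Big\rangle .
\]
Here $b_i$ runs through a basis of $V_{n_i}$, and $\bar b_i$ through the dual basis for the invariant bilinear form with $(\vac,\vac)=1$. On $V_1$ that form is $-\kappa$. The correlation functions are rational in the $w_i$. Thus $Z_{V,g}$ is an element of $\cO[[\rho_1,\dots,\rho_g]]$ with constant term $1$, where $\cO$ is the ring of holomorphic functions on the configuration space of the $w_i$. It is multiplicative under tensor products. Define
\[
F_{V,g}=Z_{V,g}\,Z_{M,g}^{-c}.
\]

We use three standard facts about this construction, for which see \cite{TW,CC}.

(a) If $T$ is an even integral symmetric matrix with nonnegative diagonal, then $e^{\pi i\tr T\Omega}$ is $\prod_i\rho_i^{T_{ii}/2}$ times an element of $\cO[[\rho]]$.

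(b) On setting $\rho_2=\dots=\rho_g=0$, the function $e^{2\pi i\Omega_{11}}$ becomes the multiplier $q$ of the remaining handle, and $Z_{V,g}$ becomes $\ch V=\sum_n\dim V_n\,q^n$.

(c) For every positive definite even lattice $L$,
\begin{equation}\label{etheta}
Z_{V_L,g}=\Theta_L(\Omega)\,Z_{M,g}^{\rk L},\qquad
\Theta_L(\Omega)=\sum_{v\in L^g}e^{\pi i\sum_{j,k}(v_j,v_k)\Omega_{jk}}.
\end{equation}
\end{construction}

\begin{definition}
A {\em symmetric series} of degree $g$ is a formal sum
\[
F=\sum_Ta(T)\,e^{\pi i\tr T\Omega}
\]
over positive semidefinite even integral $g\times g$ matrices, such that $a(U^tTU)=a(T)$ for $U\in GL_g(\Z)$. It has {\em rank at most $r$} if $a(T)=0$ whenever $\rk T>r$. By (a), it defines an element $F(\Omega)$ of $\cO[[\rho]]$. We say that $F$ {\em represents} $V$ if $F(\Omega)=F_{V,g}$.
\end{definition}

If $F$ represents $V$, then $a(0)=1$, and (b) gives
\begin{equation}\label{echar}
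\ch V=\varphi(q)^{-c}f(q),
\end{equation}
where
\[
\varphi(q)=\prod_{n\geq1}(1-q^n),\qquad f(q)=\sum_{n\geq0}a(\diag(2n,0,\dots,0))\,q^n .
\]

Let $\HH_g$ be the Siegel upper half space. Let $P_g\subset Sp(2g,\Z)$ be the parabolic subgroup, which acts by $\Omega\mapsto U\Omega U^t+S$ with $U\in GL_g(\Z)$ and $S$ integral and symmetric.

\begin{definition}
The algebra $V$ is {\em Siegel-modular in genus $g$} if $c$ is a nonnegative integer and $F_{V,g}=F(\Omega)$ for a holomorphic Siegel modular form $F$ of degree $g$ and weight $c/2$ for some $\Gamma_0(N)$. We allow a character, and for odd $c$ we use the theta multiplier.
\end{definition}

Such a form has constant term $1$. It is therefore invariant under $P_g\subset\Gamma_0(N)$, and its Fourier expansion is a symmetric series. We do not require $F$ to be unique. By \eqref{etheta}, a lattice algebra is Siegel-modular in every genus.

\begin{theorem}\label{tmain}
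Let $V$ be admissible of central charge $c\geq0$, and let
\[
g\geq\max\big(21,\;c+\sqrt{2c}+2\big).
\]
Then $V$ is Siegel-modular in genus $g$ if and only if $V\cong V_L$ for a positive definite even lattice $L$.
\end{theorem}

The next three sections are devoted to the proof.

\section{Comparison with root lattices}
\label{scomp}

Let $u_i$ be a $\kappa$-orthonormal basis of $\fg$. Define operators on $\fg$ and on $\fg\otimes\fg$ by
\[
X=\tfrac12\sum_i(\ad u_i)^2,\qquad \Psi=\sum_i\ad u_i\otimes\ad u_i .
\]
For admissible $V$, the operator $X$ is zero on the center. On a simple ideal with dual Coxeter number $h$ and level $k$, it is the scalar $h/k$. For a polynomial $p(x,\psi)$ divisible by $\psi$, put
\[
\tau_p(\fg)=\tr_{\fg\otimes\fg}\,p(X\otimes1,\Psi).
\]
The operator $\Psi$ vanishes on the tensor product of two different ideals, and on the tensor square of the center. So $\tau_p(\fg)$ is the sum of the $\tau_p(\fs)$ over the simple ideals $\fs$.

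For an irreducible simply laced root system $S$, let $\fg_S$ be the corresponding Lie algebra at level one, and let $|S|$ be the number of roots.

\begin{theorem}\label{tcomp}
Suppose that an admissible $V$ is represented by a symmetric series of degree $g$ and rank at most $r$. Then there are complex numbers $m_S$, indexed by the irreducible simply laced root systems of rank at most $r$, such that
\begin{align}
\dim\fg&=c+\sum_Sm_S|S|,\label{ec1}\\
\tr_\fg p(X)&=\sum_Sm_S\tr_{\fg_S}p(X)&&\text{if $p(0)=0$ and $\deg p<g$,}\label{ec2}\\
\tau_p(\fg)&=\sum_Sm_S\,\tau_p(\fg_S)&&\text{if $\psi\mid p(x,\psi)$ and $\deg p<g$.}\label{ec3}
\end{align}
\end{theorem}

We need two lemmas. A {\em root lattice} will mean a positive definite even lattice generated by vectors of square $2$, the zero lattice included.

\begin{lemma}\label{lroot}
Under the hypothesis of Theorem \ref{tcomp}, there are numbers $a_R$ with sum $1$, indexed by the root lattices of rank at most $\min(r,g)$, such that
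\begin{equation}\label{eroot}
Z_{V,g}\equiv\sum_Ra_R\,Z_{V_R,g}\,Z_{M,g}^{\,c-\rk R}\pmod{\rho_1^2,\dots,\rho_g^2}.
\end{equation}
\end{lemma}

\begin{proof}
Let $F$ be the series. By (a), only the matrices $T$ with diagonal entries $0$ or $2$ contribute to $F(\Omega)$ modulo the $\rho_i^2$. For such a $T$, the quotient $L_T$ of $\Z^g$ by the radical of $T$ is a root lattice. Its isometry class determines the $GL_g(\Z)$-orbit of $T$, and hence determines $a(T)$. The coefficient of $\Theta_R$ at $T$ is the number $e(L_T,R)$ of isometric embeddings of $L_T$ in $R$.

There are finitely many root lattices of rank at most $\min(r,g)$, and embeddability is a partial order on them. The matrix $e(R',R)$ is triangular for this order and has nonzero diagonal. So we can choose the $a_R$ so that $F$ and $\sum a_R\Theta_R$ have the same coefficient at each of the above $T$ of rank at most $r$. At those of larger rank, both coefficients vanish. The constant term gives $\sum a_R=1$. Now multiply by $Z_{M,g}^c$ and use \eqref{etheta}.
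\end{proof}

A {\em diagram} is either a circle, or a connected trivalent graph with a cyclic order of the half-edges at each vertex. Its {\em loop number} is its first Betti number, which is $v+1$ if there are $2v$ vertices. Place the tensor $\kappa([a,b],d)$ at each vertex of a diagram $\Gamma$, and contract along the edges using $\kappa^{-1}$. This gives a number $w_\Gamma(\fg)$. For the circle we put $w_\Gamma(\fg)=\dim\fg$. The number $w_\Gamma$ is additive over orthogonal direct sums of Lie algebras. It vanishes on abelian ones unless $\Gamma$ is the circle.

\begin{lemma}\label{lres}
Let $\Gamma$ be a diagram with loop number $\ell\leq g$. There is a linear operation $\Lambda_\Gamma$ on rational functions of the $w_i$, independent of $V$, which sends the coefficient of $\rho_1\cdots\rho_\ell$ in $Z_{V,g}$ to the constant $w_\Gamma(V_1)$.
\end{lemma}

\begin{proof}
For $a_j\in V_1$, let $G(a_1,\dots,a_n)$ be the rational function
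\[
\langle\vac',Y(a_1,z_1)\cdots Y(a_n,z_n)\vac\rangle .
\]
It is symmetric in the pairs $(a_j,z_j)$. The operator product expansion gives
\[
\Res_{z_1=z_2}G(a_1,a_2,a_3,\dots)=G([a_1,a_2],a_3,\dots),\qquad
G(a_1,a_2)=\frac{\kappa(a_1,a_2)}{(z_1-z_2)^2}.
\]
The coefficient in question is
\[
(-1)^\ell\sum_{i_1,\dots,i_\ell}G(u_{i_1},u_{i_1},\dots,u_{i_\ell},u_{i_\ell}),
\]
evaluated at $w_1,w_{-1},\dots,w_\ell,w_{-\ell}$.

Cut $\ell$ edges of $\Gamma$ so as to obtain a tree. Label the two leaves created by the $j$th cut by $w_j$ and $w_{-j}$. If two leaves are attached to one vertex, take the residue where their variables coincide, and replace them and that vertex by a single leaf. Repeat until two leaves remain, and then multiply by the square of the difference of their variables. The result is the contraction which defines $w_\Gamma(V_1)$, up to a sign depending only on the choices made.
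\end{proof}

\begin{proof}[Proof of Theorem \ref{tcomp}]
Let $\Gamma$ have loop number $\ell\leq g$. Apply $\Lambda_\Gamma$ to the coefficient of $\rho_1\cdots\rho_\ell$ in $Z_{V_R,g}Z_{M,g}^s$. The result is a polynomial in $s$. When $s$ is a nonnegative integer, the series is the partition function of $V_R\otimes M^{\otimes s}$. So the result is $w_\Gamma((V_R)_1)$ if $\Gamma$ has vertices, and $\dim(V_R)_1+s$ if $\Gamma$ is the circle. These formulas therefore hold for all $s$.

The Lie algebra $(V_R)_1$ is the sum of the $\fg_S$ over the components $S$ of the root system of $R$. Let $m_S$ be the sum over $R$ of $a_R$ times the multiplicity of $S$ in $R$. For the circle, \eqref{eroot} gives \eqref{ec1}. For any other $\Gamma$ with loop number at most $g$, it gives $w_\Gamma(\fg)=\sum m_Sw_\Gamma(\fg_S)$.

Up to a universal constant, $\tr X^j$ is the value of a circle with $j$ bubbles inserted. Likewise, for $j\geq1$, the trace of $(X^i\otimes1)\Psi^j$ is the value of two circles joined by $j$ rungs, with $i$ bubbles on the first circle. These diagrams are connected, and their loop numbers are $j+1$ and $i+j+1$. This proves \eqref{ec2} and \eqref{ec3}.
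\end{proof}

\section{A local obstruction}
\label{sloc}

We say that a simple ideal of $\fg$ has {\em type $B_n$} if it is $\fso_{2n+1}$ at level one with $n\geq2$, or if $n=1$ and it is $\fsl_2$ at level two. These are the current algebras of $2n+1$ free fermions. In each case $X=2n-1$.

\begin{theorem}\label{tlocal}
Suppose that an admissible $V$ is represented by a symmetric series of degree $g\geq21$. Then every simple ideal of $V_1$ is either simply laced of level one, or of type $B_n$ for some $n\geq1$.
\end{theorem}

No convergence is assumed here, and there is no restriction on $c$.

\begin{proof}
Let $\fs$ be simple with dual Coxeter number $h$, and first give it level one. On a summand of $\fs\otimes\fs$ where the Casimir operator has the value $C$, the operator $\Psi$ is the scalar $C/2-2h$. The standard decomposition of $\fs\otimes\fs$ (see \cite{Vo,LM}) shows that $2$ is an eigenvalue of $\Psi$. It also shows that the eigenvalues other than $2,0,-h,-2h$ are exactly the following.
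\[
\begin{array}{l|c|l}
\fs&h&\text{other eigenvalues}\\ \hline
\fsl_2,\ \fsl_3&2,\ 3&\text{none}\\
\fsl_N,\ N\geq4&N&-2\\
\fso_N,\ N=5\text{ or }N\geq7&N-2&-4,\ \ 4-N\\
\mathfrak{sp}_{2n},\ n\geq3&n+1&-1,\ \ -n-2\\
G_2&4&-10/3\\
F_4&9&-5\\
E_6,\ E_7,\ E_8&12,\ 18,\ 30&-6,\ -8,\ -12\ \text{respectively}
\end{array}
\]
For $\fso_N$, the eigenvalue $4-N=2-h$ comes from the traceless symmetric square of the vector representation. At level $k$, both $X$ and $\Psi$ are divided by $k$.

Define
\begin{equation}\label{eQ}
\begin{split}
Q(x,\psi)={}&\psi(\psi+x)(\psi+2x)(\psi-2)\\
&\cdot(\psi+2)(\psi+4)(\psi+6)(\psi+8)(\psi+12),
\end{split}
\end{equation}
and let $P=(\psi+x-2)\,Q$. By the table, $P(X\otimes1,\Psi)$ vanishes for every $\fg_S$. The polynomial $P^2$ has degree $20$, so Theorem \ref{tcomp}, with $r=g$, gives $\tau_{P^2}(\fg)=0$. All the eigenvalues involved are real, so this is a vanishing sum of squares. We conclude that for each simple ideal $\fs$ of level $k$,
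\begin{equation}\label{eP}
P(h/k,\psi_0/k)=0
\end{equation}
for every eigenvalue $\psi_0$ of $\Psi$ on $\fs\otimes\fs$ at level one.

\medskip\noindent{\bf Case 1:} $k>1$. Take $\psi_0=2$. The only factor of $P$ which can vanish is $\psi+x-2$, so $h+2=2k$. Thus $h$ is even and $x=h/k<2$. Suppose $\fs\neq\fsl_2$. The table then provides an eigenvalue $\psi_0$ with $-h<\psi_0<0$. But no factor of $P$ vanishes when $-2<-x<\psi<0$, and this contradicts \eqref{eP}. Hence $\fs=\fsl_2$ and $k=2$.

\medskip\noindent{\bf Case 2:} $k=1$. The numbers $P(n+1,-1)$ for $n\geq3$, $P(4,-10/3)$ and $P(9,-5)$ are nonzero. So \eqref{eP} excludes $\mathfrak{sp}_{2n}$ for $n\geq3$, as well as $G_2$ and $F_4$. The remaining algebras are simply laced or of type $B_n$.
\end{proof}

\begin{corollary}
Let $g\geq21$, and let $k\geq12$ be divisible by $4$. There is a Teichm\"uller modular form of genus $g$ and weight $k$ which is not the restriction of a Siegel modular form for $Sp(2g,\Z)$.
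\end{corollary}

\begin{proof}
The $\Z/2$-orbifold of the Niemeier lattice algebra with root system $A_{24}$ is holomorphic, and its currents are $\fso_{25}$ at level two \cite{DGM}. Let $V$ be its tensor product with $(k-12)/4$ copies of $V_{E_8}$. By \cite[Theorem 1.1]{CC}, $F_{V,g}$ is a Teichm\"uller modular form of weight $k$. By Theorem \ref{tlocal}, no symmetric series represents $V$.
\end{proof}

\section{Series of bounded rank}
\label{srank}

\begin{theorem}\label{trank}
Let $V$ be admissible, and let $r\geq\max(c,0)$ be an integer. Suppose that $V$ is represented by a symmetric series of rank at most $r$ and degree
\[
g\geq\max\big(21,\;r+\sqrt{2r}+2\big).
\]
Suppose also that the coefficients of the series $f$ in \eqref{echar} grow at most polynomially. Then $V\cong V_L\otimes M^{\otimes d}$ for a positive definite even lattice $L$ and an integer $d\geq0$.
\end{theorem}

We first reduce the theorem to a statement about the dimension $l$ of a Cartan subalgebra $\fh\subset\fg$. The following lemma is a variant of the characterizations of lattice algebras in \cite{LX,DM1}.

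\begin{lemma}\label{lheis}
Let $V$ be admissible, and suppose that the series $f=\varphi^c\ch V$ has polynomially bounded coefficients. Then $l\leq c$. If $l=c$, then $V\cong V_L\otimes M^{\otimes d}$ for some $L$ and $d$.
\end{lemma}

\begin{proof}
The space $\fh$ generates a copy of $M^{\otimes l}$, with conformal vector $\omega_\fh$. Its commutant $K$ has conformal vector $\omega'=\omega-\omega_\fh$, of central charge $c-l$. The joint kernel of the zero modes of $\fh$ is $V^0=M^{\otimes l}\otimes K$. Comparing characters gives
\[
\varphi(q)^{c-l}\ch K(q)\leq f(q)\qquad(0<q<1).
\]
As $q\to1$, the function $f$ is bounded by a power of $(1-q)^{-1}$, while $\varphi^{-1}$ grows exponentially in $(1-q)^{-1}$. Hence $l\leq c$.

Assume $l=c$, so that $\ch K\leq f$. The vacuum Virasoro module of central charge $0$ has exactly one nonzero proper submodule, and this submodule contains the conformal vector \cite{FF}. If $\omega'\neq0$, then $K$ therefore contains the whole vacuum module. Its character is $(1-q)/\varphi(q)$, which grows too fast. So $\omega=\omega_\fh$ and $K=\C\vac$.

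Decompose $V=\bigoplus_{\lambda\in L}V^\lambda$ into nonzero weight spaces for $\fh$, and identify $\fh$ with its dual using $\kappa$. Since $V$ is simple, it is spanned by the vectors $u_nv$ for any fixed $v\neq0$, and $Y(u,z)v\neq0$ for $u\neq0$. It follows that $L$ is a group and that each $V^\lambda$ is an irreducible $V^0$-module. Thus $V^\lambda$ is the Fock module with lowest weight $\kappa(\lambda,\lambda)/2$. This weight is a positive integer for $\lambda\neq0$.

Elements of $L$ which are independent over $\Z$ consequently have a positive definite integral Gram matrix, and so they are independent over $\C$. Hence $L$ is a positive definite even lattice of rank at most $l$. Vertex operators between Fock modules are unique up to scalars. The scalars occurring in $V$ are nonzero, and they form a $2$-cocycle on $L$ with commutator $(-1)^{\kappa(\lambda,\mu)}$. Such a cocycle is unique up to a coboundary. Therefore $V\cong V_L\otimes M^{\otimes(l-\rk L)}$.
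\end{proof}

\begin{proof}[Proof of Theorem \ref{trank}]
By Lemma \ref{lheis}, we have $l\leq c\leq r$, and it remains to show that $l=c$. Since $13+\sqrt{26}+2<21$, we may assume $r\geq13$. Let $m_S$ be as in Theorem \ref{tcomp}.

Consider the polynomial $Q$ of \eqref{eQ}, which has degree $9$. It vanishes on the whole spectrum for the algebras of types $A$ and $E$ at level one. For the currents of $N$ free fermions, that is, for type $D_n$ with $N=2n\geq8$ or type $B_n$ with $N=2n+1\geq3$, we have $x=N-2$. The only eigenvalue which can contribute is then $\psi=2-x$. (For $B_1$ the eigenvalues are $1,-1,-2$, with multiplicities $5,3,1$.) Hence for every polynomial $u(x)$,
\begin{equation}\label{eferm}
\tau_{uQ}=\tfrac12(N-1)(N+2)\,u(x)\,Q(x,2-x),
\end{equation}
where
\[
Q(x,2-x)=-2x(2+x)(2-x)(4-x)(6-x)(8-x)(10-x)(14-x).
\]
This last expression is nonzero for all $B_n$. For $D_n$ it is nonzero exactly when $n\notin\{4,5,6,8\}$. Put
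\[
\Delta=\{2n-2\mid 7\leq n\leq r,\ n\neq8\},
\]
a set of $r-7$ even integers.

We first show that $\fg$ has no ideal of type $B$. Suppose that exactly $\nu\geq1$ different types $B_n$ occur. Then $\nu(\nu+1)/2\leq l\leq r$, so $\nu<\sqrt{2r}$. The corresponding values $x=2n-1$ are odd. Let $u$ be the monic polynomial whose roots are the elements of $\Delta$ and all but one of these $\nu$ values. Then
\[
\deg uQ=9+(r-7)+(\nu-1)=r+\nu+1<g,
\]
so \eqref{ec3} applies to $uQ$. Its right side is zero. By Theorem \ref{tlocal}, every simple ideal of $\fg$ is of type $B$ or is some $\fg_S$, and its rank is at most $r$. So the left side is a positive integer multiple of \eqref{eferm} for the one remaining type $B_n$. This is nonzero, a contradiction.

Thus $[\fg,\fg]$ is a sum of algebras $\fg_S$ of rank at most $r$, with multiplicities $n_S$, say. Put $\mu_S=m_S-n_S$. Since $\dim\fg=l+\sum n_S|S|$, equation \eqref{ec1} becomes
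\begin{equation}\label{elc}
l-c=\sum_S\mu_S|S|.
\end{equation}
Equations \eqref{ec2} and \eqref{ec3} become
\begin{equation}\label{emu}
\sum_S\mu_S\tr_{\fg_S}p(X)=0,\qquad\sum_S\mu_S\,\tau_p(\fg_S)=0,
\end{equation}
for the same polynomials $p$ as before.

In the second equation of \eqref{emu}, take $p=uQ$, where the roots of $u$ are all but one of the elements of $\Delta$. The degree of $p$ is $r+1<g$. We find that $\mu_{D_n}=0$ whenever $2n-2\in\Delta$. So $\mu_S$ can be nonzero only for
\[
S=A_1,\dots,A_r,\ D_4,\ D_5,\ D_6,\ D_8,\ E_6,\ E_7,\ E_8 .
\]
Since $r\geq13$, the Coxeter numbers of these systems lie in the set
\[
\{2,\dots,r+1\}\cup\{18,30\},
\]
which has at most $r+2$ elements. Choose a polynomial $p(x)$ of degree at most $r+2<g$ such that $p(0)=0$ and $p(h)=h/(h+1)$ on this set. We have $\dim\fg_S=(h+1)\rk S$ and $|S|=h\rk S$. Hence $\tr_{\fg_S}p(X)=|S|$ for each $S$ in the list. The first equation of \eqref{emu} now says that the right side of \eqref{elc} vanishes.
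\end{proof}

\begin{proof}[Proof of Theorem \ref{tmain}]
One direction is \eqref{etheta}. For the other, let $F$ be a modular form of weight $c/2$ which represents $V$. We use the theorem of Resnikoff and Freitag \cite{Re,F2}: a Siegel modular form of degree $n$ and integral or half-integral weight less than $n/2$, for a congruence subgroup, has vanishing Fourier coefficients at all positive definite matrices.

A matrix $T$ of rank $n>c$ is equivalent under $GL_g(\Z)$ to $\diag(T_0,0)$ with $T_0$ positive definite. Then $a(T)$ is the coefficient at $T_0$ of $\Phi^{g-n}F$, where $\Phi$ is the Siegel operator. So $a(T)=0$, and $F$ has rank at most $c$.

The series $f=\Phi^{g-1}F$ is an elliptic modular form of weight $c/2$, so its coefficients are polynomially bounded. Theorem \ref{trank}, with $r=c$, gives $V\cong V_L\otimes M^{\otimes d}$. By \eqref{echar}, $f$ is then the theta series of $L$, which has weight $(c-d)/2$. Hence $d=0$.
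\end{proof}

\section{Theories on open abelian varieties}
\label{sopen}

Modularity entered the proof only through bounds on the rank and on the coefficients. Both bounds follow from a growth condition, as we now show. For other uses of growth as $\operatorname{Im}\Omega\to0$ to constrain Fourier coefficients, see \cite{BK}.

\begin{theorem}\label{tgrowth}
Let $V$ be admissible. Let $\alpha\geq0$, let $r\geq\max(c,8\alpha)$ be an integer, and let $g\geq\max(21,2r+2)$. Suppose that $F_{V,g}=F(\Omega)$ for a $P_g$-invariant holomorphic function $F$ on $\HH_g$ which satisfies
\begin{equation}\label{egrowth}
|F(A+itI)|\leq C\,t^{-\alpha g}\qquad(A\text{ real symmetric},\ 0<t\leq1).
\end{equation}
Then $V\cong V_L\otimes M^{\otimes d}$ for some $L$ and $d$.
\end{theorem}

Conversely, $V_L\otimes M^{\otimes d}$ is represented by $\Theta_L$, which satisfies \eqref{egrowth} with $\alpha=\frac12\rk L$.

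\begin{proof}
By the Koecher principle, the Fourier expansion of $F$ is a symmetric series. Parseval's identity gives
\begin{equation}\label{epars}
\sum_T|a(T)|^2e^{-2\pi t\tr T}\leq C^2t^{-2\alpha g}.
\end{equation}
Taking $t=1/\tr T$ shows that $a(T)$ is polynomially bounded in $\tr T$.

Put $s=r+1$, and suppose that $a(T)\neq0$ for some $T$ of rank at least $s$. After a change of basis, the upper left $s\times s$ block $T_{11}$ of $T$ is positive definite. Consider the matrices $U^tTU$ with
\[
U=\begin{pmatrix}I_s&B\\0&I_{g-s}\end{pmatrix},
\]
where $B$ is integral with entries of absolute value at most $t^{-1/2}$. They are distinct, since their upper right block is $T_{11}B+T_{12}$. Their traces are $O(1/t)$, and $F$ has the coefficient $a(T)$ at each of them. So the left side of \eqref{epars} is at least a positive constant times $t^{-s(g-s)/2}$. But $g\geq2s$, so
\[
s(g-s)/2\geq sg/4>2\alpha g .
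\]
This contradicts \eqref{epars} as $t\to0$. Thus $F$ has rank at most $r$, and Theorem \ref{trank} applies.
\end{proof}

We can now return to the question of the introduction. Only the closed sector of a theory on $\cJ$ will be needed. We isolate it in a definition, so that the result does not depend on the details of the gluing axioms.

\begin{definition}\label{dfac}
The theory $V$ {\em factors through abelian varieties in genus $g$} if there are a finite-dimensional space $E$, a holomorphic map $G:\HH_g\to E$ and a functional $e\in E^*$ with the following properties.
\begin{enumerate}
\item The map $G$ is a modular form of weight $c/2$ for a projective representation $\sigma$ of $Sp(2g,\Z)$ on $E$ with finite image.
\item The line spanned by $e$ is stable under $P_g$.
\item $F_{V,g}=e(G(\Omega))$.
\end{enumerate}
\end{definition}

\begin{remark}
This is what a factorization of a strongly rational theory through $\cJ$, compatible with its modular functor, provides on closed surfaces. The space $E$ is the space of conformal blocks, and $G$ is the vacuum element. The functional $e$ selects the summand in which the $g$ sewing circles carry the vacuum label. Its line is stable under the handlebody group, whose image in $Sp(2g,\Z)$ is $P_g$. Finiteness of the image is automatic for $g\geq2$. Indeed, Dehn twists have finite projective order because conformal weights are rational \cite{DLM}, and a nontrivial power of a transvection normally generates a subgroup of finite index \cite{Me}.
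\end{remark}

\begin{corollary}\label{cfk}
Let $V$ be strongly rational with $c\geq 0$. If $V$ factors through abelian varieties in one genus $g\geq\max(21,8c+4)$, then $V$ is a lattice algebra. In particular, the strongly rational theories which factor through $\cJ$ are exactly the lattice theories.
\end{corollary}

The condition $c\geq0$ is no restriction in the last statement, since there are no nonzero modular forms of negative weight.

\begin{proof}
The function $F=e\circ G$ transforms under $P_g$ by a character. It tends to $1$ as the sewing parameters tend to $0$, so this character is trivial.

For $\gamma\in Sp(2g,\Z)$, let $j(\gamma,\Omega)$ be the usual determinant automorphy factor. Choose branches of its powers, and write
\[
G(\gamma\Omega)=j(\gamma,\Omega)^{c/2}\sigma(\gamma)G(\Omega).
\]
The map $\gamma\mapsto|\det\sigma(\gamma)|$ is a character of a perfect group, so it is trivial. As the projective image is finite, the $\sigma(\gamma)$ are unitary for some inner product on $E$.

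By the Koecher principle, $G$ is bounded on Siegel's fundamental domain. We also have the standard bound $|j(\gamma,A+itI)|\geq t^g$ for $t\leq1$. Choosing $\gamma$ to move $A+itI$ into the fundamental domain, we obtain \eqref{egrowth} with $\alpha=c/2$.

Theorem \ref{tgrowth}, with $r=\lceil4c\rceil$, now gives $V\cong V_L\otimes M^{\otimes d}$. Rationality forces $d=0$. Conversely, lattice theories factor through $\cJ$ by \cite{FK}.
\end{proof}

\section{Other theories in small genus}
\label{slow}

\begin{theorem}\label{tlow}
For every $g\geq3$ there is a strongly rational holomorphic vertex operator algebra $V$ with $c=4^g$ and $V_1=0$, such that $F_{V,g}$ is the restriction of a Siegel modular form of weight $c/2$ for $Sp(2g,\Z)$.
\end{theorem}

Such a $V$ is not a lattice algebra. We will nevertheless express $Z_{V,g}$ as a linear combination of lattice partition functions. The tool is the following counting lemma.

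\begin{lemma}\label{lgrade}
Let $W=\bigoplus_{a\in A}W^a$ be a vertex operator algebra graded by a finite $\mathbb{F}_2$-vector space $A$, with conformal vector in $W^0$. For a subspace $B\subset A$, put $W^B=\bigoplus_{a\in B}W^a$.
\begin{enumerate}
\item $Z_{W,g}$ is a linear combination of the $Z_{W^B,g}$ with $\dim B\leq g$.
\item $Z_{W^0,g}$ is a linear combination of the $Z_{W^B,g}$ with $\dim A/B\leq g$.
\end{enumerate}
\end{lemma}

\begin{proof}
The spaces $W^a$ are mutually orthogonal. Using homogeneous bases, we can write $Z_{W^B,g}=\sum_{a\in B^g}z(a)$ with $z(a)$ independent of $B$. So it suffices to prove the corresponding statements for indicator functions on $A^g$.

The sets $B^g$ with $\dim B\leq g$ cover $A^g$, and the family of these sets is closed under intersection. Inclusion and exclusion gives (1). To obtain (2), apply this identity to the dual space of $A$ and take the Fourier transform.
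\end{proof}

We recall what we need about framed algebras \cite{DGH,LY}. A framed algebra $V$ is a simple conformal extension of the $n$th tensor power of the Ising algebra $L(\frac12,0)$. It is strongly rational, with $c=n/2$, and it has two structure codes $C,D\subset\mathbb{F}_2^n$. There is a grading $V=\bigoplus_{\delta\in D}V^\delta$, where $\delta$ records the tensor factors of lowest weight $\frac1{16}$. The part $V^0$ is the code algebra $V_C$, and the words of $C$ record the factors of lowest weight $\frac12$. Lam and Yamauchi \cite{LY} prove the following.

(i) Suppose that $16\mid n$, that $D$ contains the all-one word $\mathbf e$, and that all weights in $D$ are divisible by $8$. Then there is a holomorphic framed algebra with codes $(D^\perp,D)$.

(ii) A framed algebra $U$ with codes $(C,B)$ is a simple current extension of $V_C$. If $C'$ is an even code with $C\subset C'\subset B^\perp$, then the induced module
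\[
\bigoplus_{\gamma\in C'/C}V_{C+\gamma}\boxtimes_{V_C}U
\]
is a framed algebra with codes $(C',B)$.

The algebra in (ii) is graded by $C'/C$. Its part of degree zero is isomorphic to $U$, by the uniqueness of simple current extensions \cite{DM1}.

\begin{proof}[Proof of Theorem \ref{tlow}]
Put $m=2g+1$, and index the coordinates by $\mathbb{F}_2^m$, so that $n=2^m$. Let $D$ be the Reed--Muller code of affine functions on $\mathbb{F}_2^m$, and let $C=D^\perp$. By (i), there is a holomorphic framed algebra $V$ with these codes. Its central charge is $4^g$. The code $C$ has minimal weight $4$, and the nonzero words of $D$ have weight at least $64$. Hence $V_1=0$.

Apply Lemma \ref{lgrade}(1) to the grading of $V$ by $D/\langle\mathbf e\rangle$. It expresses $Z_{V,g}$ through the $Z_{V^B,g}$, where $\mathbf e\in B\subset D$ and $\dim B\leq g+1$.

Fix such a $B$. The code $B^\perp$ is even, since $\mathbf e\in B$. By (ii), $V^B$ is the degree zero part of an algebra graded by $B^\perp/C$. Lemma \ref{lgrade}(2) then expresses $Z_{V^B,g}$ through the partition functions of framed algebras $U$ with codes $(B_1^\perp,B)$, where
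\[
B\subset B_1\subset D,\qquad\dim B_1\leq2g+1 .
\]

The space $B_1$ is spanned by $\mathbf e$ and at most $2g<m$ linear functions. These functions have a common zero $t\neq0$. So $B_1^\perp$ contains the $n/2$ disjoint words of weight two with supports $\{y,y+t\}$. Each of these words gives a copy of
\[
L(\tfrac12,0)^{\otimes2}\oplus L(\tfrac12,\tfrac12)^{\otimes2}\cong V_{2\Z}.
\]
Thus $U$ is a simple conformal extension of $V_{2\Z}^{\otimes c}$. As in the last part of the proof of Lemma \ref{lheis}, it is the algebra of an even lattice containing $(2\Z)^c$ with finite index.

These lattices have rank divisible by $8$, square determinant, and level dividing $8$. By \eqref{etheta}, it follows that $F_{V,g}=F(\Omega)$ for a modular form $F$ of weight $c/2$ for $\Gamma_0(8)$.

Finally, $F_{V,g}$ is a Teichm\"uller modular form of weight $c/2$, by \cite[Theorem 1.1]{CC}. The mapping class group maps onto $Sp(2g,\Z)$, so all the translates $F|_{c/2}\gamma$ have the same pullback to Teichm\"uller space. Their average over $\Gamma_0(8)\backslash Sp(2g,\Z)$ is the required form.
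\end{proof}

\end{document}
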